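\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Theorem}{Theorem}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rmd}{\,\mathrm{d}}
\newcommand{\sM}{\sqrt{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title{Nonlinear diffusion of a rarefied gas in a pipe\\ via slow manifolds and hypocoercivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A gas in a long pipe drifts from high density to low at a rate that, as Knudsen observed in 1909, is not a monotone function of the density. The standard model of this flow is a nonlinear diffusion equation, obtained from the Boltzmann equation by a formal expansion. We justify the model for hard spheres in an infinite pipe with a diffusely reflecting isothermal wall. If the initial state is close to a resting Maxwellian whose density varies slowly along the pipe, between arbitrary positive bounds, then the Boltzmann equation has a global solution, which stays close to the solution of the diffusion equation for all time. It converges to a self-similar wave when the densities at the two ends differ, whatever their ratio, and has Gaussian asymptotics when they agree. The diffusion coefficient is shown to have Knudsen's minimum for every smooth cross section. The proof splits the solution into a part slaved to the density gradient and a remainder, which is controlled by hypocoercivity.
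\end{abstract}

\section{Introduction}

In 1909 Knudsen \cite{Kn} measured the flow of gases through long capillaries over a wide range of pressures. At high pressure he recovered Poiseuille's law, under which the flux produced by a given pressure gradient is proportional to the density. At low pressure the flux tended to a positive limit, and in between it passed through a minimum. All three regimes are described by one nonlinear diffusion equation for the density, whose coefficient comes from a kinetic problem in the cross section. This equation is the standard model for rarefied flow in long channels \cite{AD,ADTY,SS,Sone}, but its derivation from the nonlinear Boltzmann equation has, as far as we know, remained formal. We prove it here, for all time and for density variations of any size. The strategy is the one that Beck, Chaudhary and Wayne \cite{BCW} introduced for Taylor dispersion \cite{Ta}. Other rigorous work is discussed at the end of this section.

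Let $\Omega\subset\R^2$ be a bounded, connected, open set with smooth boundary and outward normal $n$. After a scaling we may assume that $|\Omega|=1$. Write $z=(x,y)\in\R\times\Omega$ for position and $v=(v_1,v_\perp)\in\R^3$ for velocity. The distribution $F(t,z,v)$ of a hard sphere gas satisfies
\begin{equation}\label{E:boltz}
\partial_tF+v\cdot\nabla_zF=Q(F,F),\qquad
Q(F,G)=\int_{\R^3}\int_{S^2}|(v-v_*)\cdot\omega|\,\big[F(v')G(v_*')-F(v)G(v_*)\big]\rmd\omega\rmd v_*,
\end{equation}
where $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v_*+((v-v_*)\cdot\omega)\omega$. Let $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. Diffuse reflection at a wall of unit temperature means that $f=F/\sM$ obeys
\begin{equation}\label{E:bc}
f=\sigma[f]\sM\quad\text{for } y\in\partial\Omega,\ v\cdot n<0,\qquad
\sigma[f]:=\sqrt{2\pi}\int_{v\cdot n>0}f\sM\,(v\cdot n)\rmd v .
\end{equation}
The wall absorbs momentum and energy, so only mass is conserved. We therefore single out the density averaged over the cross section:
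\[
F=\rho M+\sM g,\qquad \rho(t,x)=\Pi f:=\int_\Omega\int_{\R^3}f\sM\rmd v\rmd y,\qquad \Pi g=0 .
\]
Set $\Gamma(f,g)=M^{-1/2}Q(\sM f,\sM g)$ and $Lg=-\Gamma(\sM,g)-\Gamma(g,\sM)$. Then
\begin{align}
&\rho_t+J_x=0,\qquad J=\Pi(v_1g),\label{E:rho}\\
&\partial_tg+v\cdot\nabla_zg+\rho Lg=-\rho_xv_1\sM-\rho_t\sM+\Gamma(g,g).\label{E:g}
\end{align}
The factor $\rho$ in front of $L$ is the inverse of the local Knudsen number.

Suppose that $\rho$ varies slowly in $x$. Collisions with the wall and between particles damp $g$ in a time of order one, after which \eqref{E:g} should reduce to the balance $(v_\perp\cdot\nabla_y+\rho L)g\approx-\rho_xv_1\sM$. This leads to the cell problem
\begin{equation}\label{E:cell}
(v_\perp\cdot\nabla_y+rL)\varphi_r=v_1\sM\ \ \text{in }\Omega\times\R^3,\qquad \varphi_r=0\ \ \text{for }y\in\partial\Omega,\ v\cdot n<0,
\end{equation}
with parameter $r>0$. We expect the solution to approach the graph $g=-\rho_x\varphi_\rho$, which we call the slow manifold, although it is only approximately invariant. On this graph \eqref{E:rho} becomes
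\begin{equation}\label{E:diff}
\bar\rho_t=\big(D(\bar\rho)\bar\rho_x\big)_x,\qquad D(r):=\Pi(v_1\varphi_r).
\end{equation}
For a dense gas $D$ is of the order of the inverse Knudsen number, just as Taylor's coefficient is of the order of the inverse molecular diffusivity.

In \cite{BCW} the cross-sectional modes of a solute are slaved to the gradient of its mean in the same way. There, a change of variables measures the distance to the slaved state, and a hypocoercive functional \cite{Vi} supplies the damping that the plain energy estimate misses. We use both devices, but two new difficulties arise. First, $\rho$ is an unknown coefficient with variations of order one, so we cannot work one Fourier mode at a time. We use instead a hypocoercive functional that does not depend on $\rho$. Second, the nonlinearity is not small. The energy estimate for $\rho_x$ produces the term $\int\rho_x^4$, which has the same size as the dissipation $\int\rho_{xx}^2$ when the oscillation of $\rho$ is large. For \eqref{E:diff} this term disappears when $\bar\rho$ is replaced by $\int^{\bar\rho}D$. The same cancellation is available for the Boltzmann equation once the slaved part of $g$ has been removed, and the resulting estimates have a triangular structure that closes.

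The results are stated in \S\ref{S:setup}. In \S\ref{S:slow} we construct the slow manifold and study $D$. In \S\ref{S:rem} we control the remainder and prove global existence. The comparison with \eqref{E:diff} is made in \S\ref{S:compare}.

We now describe the closest rigorous work. For a gas without collisions the problem is linear, and diffusion limits in thin tubes and channels are known \cite{Bab,BBP,BGT}. For the nonlinear equation with diffuse reflection in bounded domains, Guo \cite{Guo} developed the $L^2$--$L^\infty$ theory near a global Maxwellian; see also \cite{EGKM,BCMT}. Duan and Wang \cite{DW} allow data of large amplitude but small relative entropy. Chen, Duan and Zhang \cite{CDZ} constructed global solutions in an infinite layer and in a planar channel, with decay rates in the layer, and Chen, Duan and Liu \cite{CDL} identified the linear heat equation as the asymptotic law in the layer. In these two works the solution stays near a single global Maxwellian, so the dependence of $D$ on the density is not seen. Our solutions need not be close to any global Maxwellian, and their relative entropy may be infinite.

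The cell problem \eqref{E:cell} has a large literature of its own. The decrease of the flow rate at low density was explained in \cite{PP} and computed for model equations in \cite{CS}. For hard spheres, highly rarefied flow was analyzed between plates in \cite{CCLS} and in a circular pipe in \cite{FT}. Theorem \ref{thm:2} below is a short proof of the expected behavior for a general cross section. Finally, Taylor dispersion in the whole space was studied for the Boltzmann equation in \cite{BCD}, and nonlinear diffusion waves are familiar from gas dynamics with friction \cite{HL,Zh}.

\section{Set-up and main results}\label{S:setup}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and inner product in all the variables, other than $t$, on which a function depends. Let $w(v)=(1+|v|^2)^{3/2}$ and
\[
\|f\|_Y=\esssup_{y,v}w|f(y,v)|,\qquad
\|f\|_X=\esssup_{y,v}w\|f(\cdot,y,v)\|_{L^2(\R)},\qquad
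\|f\|_{X^3}=\sum_{j=0}^3\|\partial_x^jf\|_X .
\]
The size of a state is measured by
\[
N(t)=\|\rho_x(t)\|_{H^2(\R)}+\|g(t)\|_{X^3},
\]
which involves $\rho$ only through its derivatives. A solution is a function $F$ with $(F-\rho_0M)/\sM\in L^\infty_{\rm loc}([0,\infty);X^3)$, where $\rho_0=\rho(0)$, that satisfies \eqref{E:boltz}--\eqref{E:bc} along almost every characteristic. Part (i) of the main theorem is proved in \S\ref{S:rem}, and parts (ii) and (iii) in \S\ref{S:compare}.

\begin{Theorem}\label{thm:1}
Let $0<r_-<r_+<\infty$. There are $\delta_0,C>0$, depending only on $r_\pm$ and $\Omega$, with the following property. Let $F_0=\rho_0M+\sM g_0\ge0$ satisfy $\Pi g_0=0$ and
\[
r_-\le\rho_0\le r_+,\qquad \delta:=\|\rho_0'\|_{H^2}+\|g_0\|_{X^3}\le\delta_0,
\]
and let $\bar\rho$ be the solution of \eqref{E:diff} with $\bar\rho(0)=\rho_0$.
\begin{enumerate}
\item Problem \eqref{E:boltz}--\eqref{E:bc} has a unique global solution with data $F_0$ such that $N(t)\le C\delta$ and $r_--C\delta\le\rho\le r_++C\delta$ for all $t\ge0$. This solution is nonnegative.
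\item For all $t\ge0$,
\[
\Big\|\frac{F(t)-\bar\rho(t)M}{\sM}\Big\|+\Big\|w\,\frac{F(t)-\bar\rho(t)M}{\sM}\Big\|_{L^\infty}\le C\delta .
\]
\item Suppose also that $(1+x^2)\rho_0'\in L^1(\R)$. Let $\Theta(x/\sqrt t)$ be the solution of \eqref{E:diff} that is initially equal to $\rho_0(-\infty)$ for $x<0$ and to $\rho_0(+\infty)$ for $x>0$. There is a constant $C'$, depending on the data, such that for $t\ge1$
\[
\Big\|w\,\frac{F(t)-\Theta(x/\sqrt t)M}{\sM}\Big\|_{L^\infty}\le C't^{-1/4}.
\]
If $\rho_0(\pm\infty)=\rho_\infty$, then with $D_\infty=D(\rho_\infty)$ and $m=\int(\rho_0-\rho_\infty)\rmd x$,
\[
\Big\|\frac{F(t)-\rho_\infty M}{\sM}-\frac{m}{\sqrt{4\pi D_\infty t}}\,e^{-\frac{x^2}{4D_\infty t}}\sM\Big\|\le C't^{-1/2}.
\]
\end{enumerate}
\end{Theorem}

For $\rho_0(x)=R_0(\varepsilon x)$ we have $\|\rho_0'\|_{H^2}\le\sqrt\varepsilon\,\|R_0'\|_{H^2}$ when $\varepsilon\le1$. Since \eqref{E:diff} is invariant under parabolic scaling, we obtain the limit of a long thin pipe.

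\begin{Corollary}
Let $R_0$ be any function with $0<\inf R_0\le\sup R_0<\infty$ and $R_0'\in H^2(\R)$, and let $R$ solve \eqref{E:diff} with data $R_0$. For all small $\varepsilon>0$ the solution $F^\varepsilon$ with data $R_0(\varepsilon x)M$ is global, and
\[
|F^\varepsilon(t,x,y,v)-R(\varepsilon^2t,\varepsilon x)M(v)|\le C\sqrt\varepsilon\,w^{-1}\sM\qquad\text{for all }t\ge0,
\]
where $C$ depends only on $R_0$ and $\Omega$.
\end{Corollary}

The second theorem describes the coefficient. Let $\tau(y,v)=\inf\{s>0:y-sv_\perp\notin\Omega\}$ be the backward exit time, and let $D_0=\int_\Omega\int v_1^2M\tau\rmd v\rmd y$ be Knudsen's free molecular constant. It is finite because $\tau\le C/|v_\perp|$.

\begin{Theorem}\label{thm:2}
The function $D$ is positive and real analytic on $(0,\infty)$, and $cr\le D(r)\le Cr$ for $r\ge1$. As $r\to0$, $D(r)\to D_0$ and $D(r)\le D_0-cr\log(1/r)$. In particular, $D$ attains its infimum at some $r_*\in(0,\infty)$, and $D(r_*)<D_0$.
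\end{Theorem}

\begin{Remark}
The ratio $r_+/r_-$ is arbitrary, so a single solution may be nearly free molecular at one end of the pipe and nearly a continuum at the other. However, $\delta_0$ depends on $r_\pm$. We do not treat vacuum or a varying wall temperature, and we do not claim that the rates in (iii) are optimal.
\end{Remark}

\begin{Remark}
Theorem \ref{thm:1} also holds for the planar channel $\Omega=(0,1)$, with $F$ independent of the third space variable and $v_\perp$ replaced by $v_2$. The only change in its proof is that the Jacobian $s^2$ in Lemma \ref{lem:sup} becomes $s$.
\end{Remark}

We will use the following standard properties of the collision operator; see \cite[Ch.~7]{CIP} and \cite{Guo}. The operator $L=\nu(v)-K$ is self-adjoint on $L^2(\R^3)$, with $\nu(v)$ comparable to $1+|v|$ and $K$ bounded. Its kernel is spanned by $\sM$, $v_i\sM$ and $|v|^2\sM$. Let $P$ be the orthogonal projection onto the kernel, $f^\perp=f-Pf$, and $\|f\|_\nu=\|\nu^{1/2}f\|$. Then
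\begin{equation}\label{E:gap}
\langle Lf,f\rangle\ge c\|f^\perp\|_\nu^2,\qquad\|\nu^{-1/2}Lf\|\le C\|f^\perp\|_\nu .
\end{equation}
Moreover $K=K_2-K_1$, where the gain part $K_2$ and the loss part $K_1$ have nonnegative kernels. The kernel $k$ of $\tilde K=K_1+K_2$ satisfies
\begin{equation}\label{E:grad}
k(v,v')\le C\Big(|v-v'|+\frac1{|v-v'|}\Big)e^{-|v-v'|^2/8},\qquad
\int k(v,v')\frac{w(v)}{w(v')}\rmd v'\le\frac C{1+|v|}.
\end{equation}
Finally, $\int\Gamma(f,g)\sM\rmd v=0$, and the gain and loss parts $\Gamma^\pm$ of $\Gamma$ are positive bilinear operators with
\begin{equation}\label{E:Gamma}
\|\nu^{-1/2}\Gamma(f,g)\|_{L^2_v}\le C\|\nu^{1/2}f\|_{L^2_v}\|\nu^{1/2}g\|_{L^2_v},\qquad
\Gamma^\pm(w^{-1},w^{-1})\le C\nu/w .
\end{equation}
Since $\nu/w^2$ is integrable, $\|f\|_\nu\le C\|f\|_X$. The solutions below have traces on the wall that obey the same weighted bounds as the solutions themselves, so Green's formula applies to them \cite[Ch.~9]{CIP}. Differential inequalities in $t$ are meant in integrated form.

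\subsection{Preparation: transport in the cross section}

Suppose that $\partial_tf+v\cdot\nabla_zf+r(t,x)\nu f=S$, with \eqref{E:bc} and $r\ge r_0>0$. Translations in $x$ preserve the norm of $L^2(\R)$. Hence, by Duhamel's formula and Minkowski's inequality, $G=\|f\|_{L^2_x}$ and $H=\|S\|_{L^2_x}$ satisfy
\begin{equation}\label{E:mild}
\begin{split}
G(t,y,v)\le{}&\mathbf 1_{t<\tau}\,e^{-r_0\nu t}G(0,y-tv_\perp,v)+\mathbf 1_{t\ge\tau}\,e^{-r_0\nu\tau}\sM\,\sigma[G](t-\tau,y-\tau v_\perp)\\
&+\int_0^{\min(t,\tau)}e^{-r_0\nu s}H(t-s,y-sv_\perp,v)\rmd s,
\end{split}
\end{equation}
both in $\Omega\times\R^3$ and on the outgoing boundary. The next lemma is a version of the $L^2$--$L^\infty$ estimate of \cite{Guo}.

\begin{Lemma}\label{lem:sup}
Let $G\ge0$ be bounded in $Y$ on $[0,T]$, together with its outgoing trace, and satisfy \eqref{E:mild}. The constants below do not depend on $T$.
\begin{enumerate}
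\item If $H=H_1+H_2$, then $\sup_t\|G\|_Y\le C\big(\|G(0)\|_Y+\sup_t\|H_1/\nu\|_Y+T\sup_t\|H_2\|_Y\big)$.
\item If $H=H_1+r_1\tilde KG$ for a constant $r_1$, then
\[
\|G(t)\|_Y\le Ce^{-ct}\|G(0)\|_Y+C\sup_{s\le t}e^{-c(t-s)}\big(\|H_1(s)/\nu\|_Y+\|G(s)\|\big).
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $\sigma[\sM]=1$, and $\Omega$ contains a disc of fixed radius tangent at any given boundary point. Therefore
\begin{equation}\label{E:contr}
\sigma[e^{-r_0\nu\tau}\sM]\le1-c_0\quad\text{on }\partial\Omega
\end{equation}
for some $c_0>0$. Let $\Sigma$ be the supremum of $\sigma[G]$, and let $A$ be the bracket in (i). The first and third terms of \eqref{E:mild} are at most $CA/w$. Applying $\sigma$ gives $\Sigma\le(1-c_0)\Sigma+CA$, and (i) follows.

For (ii), note that for small $c$ the function $e^{ct}G$ satisfies the same hypotheses, with $r_0/2$ in place of $r_0$ and $e^{ct}H_1$ in place of $H_1$. So it suffices to prove that $\cG:=\sup_t\|G\|_Y\le C(A+B)$, where now $A=\|G(0)\|_Y+\sup_t\|H_1/\nu\|_Y$ and $B=\sup_t\|G\|$. We use the second bound in \eqref{E:grad} for large $v$, and otherwise cut off the singularity and the tail of $k$. This gives, for each $\epsilon>0$, a number $R_\epsilon$ such that
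\begin{equation}\label{E:Kcut}
w\tilde KG\le\epsilon\cG+R_\epsilon\int_{|v'|\le R_\epsilon}G\rmd v' .
\end{equation}
Let $I\le C\cG/w$ be the contribution of $r_1\tilde KG$ to the integral in \eqref{E:mild}. We claim that for all $R,\epsilon>0$ and $y\in\overline\Omega$,
\begin{equation}\label{E:avg}
\int_{|v|\le R}I(t,y,v)\rmd v\le\epsilon\cG+C_{R,\epsilon}B .
\end{equation}
The times $s\le s_0$ contribute at most $CR^3s_0\cG$. For $s\ge s_0$, insert \eqref{E:Kcut} with a parameter $\epsilon'$. Its first term contributes at most $CR^3\epsilon'\cG$. In its second term substitute $y'=y-sv_\perp$, which has Jacobian $s^2$. By Cauchy--Schwarz this term contributes at most $C(R,s_0,\epsilon')B$. Taking $s_0$ and $\epsilon'$ small proves \eqref{E:avg}.

Now apply $\sigma$ to \eqref{E:mild}. Using \eqref{E:contr}, \eqref{E:avg}, and $I\le C\cG/w$ for large $v$, we find $\Sigma\le\epsilon\cG+C_\epsilon(A+B)$ for every $\epsilon$. Integrating \eqref{E:mild} over $|v|\le R$ then gives $\int_{|v|\le R}G\rmd v\le\epsilon\cG+C_{R,\epsilon}(A+B)$ for every $R$ and $\epsilon$. By \eqref{E:Kcut}, the same type of bound holds for $w\tilde KG$. A last use of \eqref{E:mild} yields $\cG\le C\epsilon\cG+C_\epsilon(A+B)$, and we choose $\epsilon$ small.
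\end{proof}

Inequality \eqref{E:contr} also shows that the linear problem above is uniquely solvable in $L^\infty(0,T;X)$ when $f(0)\in X$ and $S/\nu\in L^\infty(0,T;X)$. Indeed, Duhamel's formula reduces it to a strict contraction for $\sigma[f]$.

\subsection{Separation into the slaved part and the remainder}

We will see in \S\ref{S:slow} that $r\mapsto\varphi_r\in Y$ is smooth and that $\varphi_r$ is odd in $v_1$. Thus $\Pi\varphi_r=0$ and $\sigma[\varphi_r]=0$, so $\varphi_r$ satisfies \eqref{E:bc}. Define the remainder by
\begin{equation}\label{E:defh}
h=g+\rho_x\varphi_\rho .
\end{equation}
It satisfies $\Pi h=0$ and \eqref{E:bc}. By \eqref{E:g} and \eqref{E:cell},
\begin{equation}\label{E:h}
\partial_th+v\cdot\nabla_zh+\rho Lh=S_h:=(\partial_t+v_1\partial_x)(\rho_x\varphi_\rho)-\rho_t\sM+\Gamma(g,g).
\end{equation}
The source term $-\rho_xv_1\sM$ has cancelled. With $U(r)=\int_{r_-}^rD$, equation \eqref{E:rho} becomes
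\begin{equation}\label{E:rho2}
\rho_t=\big(U(\rho)_x-Z\big)_x,\qquad Z=\Pi(v_1h).
\end{equation}

Equation \eqref{E:h} loses derivatives in $x$, so for the highest derivatives we return to the original unknown. Let $g_j=\partial_x^jg$ and $f_j=\partial_x^jf=(\partial_x^j\rho)\sM+g_j$. For $j=1,2,3$,
\begin{equation}\label{E:fj}
\partial_tf_j+v\cdot\nabla_zf_j+\rho Lf_j=S_j:=\partial_x^j\Gamma(g,g)-\sum_{i=1}^j\binom ji(\partial_x^i\rho)Lg_{j-i},\qquad\Pi S_j=0,
\end{equation}
again with the boundary condition \eqref{E:bc}.

\section{The slow manifold and the Knudsen minimum}\label{S:slow}

In this section we solve the cell problem and then prove Theorem \ref{thm:2}. No function here depends on $x$.

\begin{Proposition}\label{prop:cell}
For each $r>0$, problem \eqref{E:cell} has a unique solution $\varphi_r\in Y$. It is odd in $v_1$ and is a real analytic function of $r$ with values in $Y$.
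\end{Proposition}

\begin{proof}
Let $\mathcal Y$ be the Banach space of $\varphi\in Y$ that vanish on the incoming boundary and satisfy $\nu^{-1}v_\perp\cdot\nabla_y\varphi\in Y$. For $s\in[0,1]$ let $L_s=\nu-sK=sL+(1-s)\nu$. The operators $v_\perp\cdot\nabla_y+rL_s$ are bounded from $\mathcal Y$ to $\nu Y$. For $s=0$ the inverse is
\[
T_rS=\int_0^\tau e^{-r\nu t}S(y-tv_\perp,v)\rmd t .
\]
By the method of continuity, it is enough to bound solutions of $(v_\perp\cdot\nabla_y+rL_s)\varphi=S$ uniformly in $s$.

Green's formula gives $r\langle L_s\varphi,\varphi\rangle\le\langle S,\varphi\rangle$. By \eqref{E:gap}, and because $0\le L_s\le C\nu$ as quadratic forms,
\[
\|\varphi^\perp\|_\nu^2+\|\nu^{-1/2}L_s\varphi\|^2\le C\langle L_s\varphi,\varphi\rangle .
\]
On the set $\mathcal V=\{|v|\le2,\ |v_\perp|\ge1\}$ the exit time is bounded. Integration along characteristics therefore gives $\|\mathbf 1_{\mathcal V}\varphi\|\le C\|\nu^{-1/2}(S-rL_s\varphi)\|$. Since the kernel of $L$ is finite dimensional, $\|P\varphi\|_\nu\le C\|\mathbf 1_{\mathcal V}P\varphi\|$. Hence
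\begin{equation}\label{E:cellL2}
\|\varphi\|_\nu\le C\|\nu^{-1/2}S\|+C(1+r)\langle L_s\varphi,\varphi\rangle^{1/2},
\end{equation}
with $C$ independent of $r$ and $s$. It follows that $\|\varphi\|_\nu\le C_r\|\nu^{-1/2}S\|$. Apply Lemma \ref{lem:sup}(ii) to the time-independent function $G=|\varphi|$ and let $t\to\infty$. This gives $\|\varphi\|_Y\le C_r\|S/\nu\|_Y$, as required.

The operator $v_\perp\cdot\nabla_y+rL$ is affine in $r$, so its inverse is analytic in $r$. It commutes with the reflection $v_1\mapsto-v_1$, so $\varphi_r$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Analyticity follows from Proposition \ref{prop:cell}. Write $\varphi=\varphi_r$.

{\bf Step 1: Positivity and high densities.} Green's formula gives
\[
D(r)=\langle v_1\sM,\varphi\rangle\ge r\langle L\varphi,\varphi\rangle\ge cr\|\varphi^\perp\|^2 .
\]
Fix $\zeta\in C_c^\infty(\Omega)$ with $\int\zeta=1$, and test \eqref{E:cell} with $\zeta v_1\sM$. The functions $v_1v_2\sM$ and $v_1v_3\sM$ are orthogonal to the kernel of $L$, so
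\[
1=-\langle\varphi,v_1(v_\perp\cdot\nabla\zeta)\sM\rangle\le C\|\varphi^\perp\|\le C\sqrt{D(r)/r}.
\]
Thus $D(r)\ge cr$ for all $r>0$. For $r\ge1$, \eqref{E:cellL2} gives $D\le\|\varphi\|\le C+C\sqrt{rD}$, so $D\le Cr$.

{\bf Step 2: Low densities.} We have $\varphi=T_r(v_1\sM+rK\varphi)$ and $\tau\le C/|v_\perp|$. With $\kappa=\|K\varphi\|_{L^\infty}<\infty$, this gives $|\varphi|\le C(1+r\kappa)/|v_\perp|$. By \eqref{E:grad} and H\"older's inequality with exponents $5/2$ and $5/3$ on unit cubes,
\[
\sup_v\int k(v,v')|v'_\perp|^{-1}\rmd v'<\infty .
\]
Hence $\kappa\le C(1+r\kappa)$, and $\kappa\le C$ for small $r$. It follows that $\langle v_1\sM,T_rK\varphi\rangle=O(1)$, and therefore
\[
D(r)=\int_\Omega\int v_1^2M\,\frac{1-e^{-r\nu\tau}}{r\nu}\rmd v\rmd y+O(r).
\]
This tends to $D_0$ by dominated convergence. The difference $\tau-(1-e^{-r\nu\tau})/(r\nu)$ is nonnegative, and it is at least $r\nu\tau^2/3$ when $r\nu\tau\le1$. Restrict $y$ to a disc compactly contained in $\Omega$, where $\tau\ge c/|v_\perp|$, and $v$ to $|v_1|\le1$, $Cr\le|v_\perp|\le1$. We find
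\[
D_0-D(r)\ge cr\int_{Cr\le|v_\perp|\le1}\frac{\rmd v_\perp}{|v_\perp|^2}-Cr\ge c'r\log(1/r)
\]
for small $r$. Since $D$ is continuous and tends to infinity as $r\to\infty$, it has a minimum below $D_0$.
\end{proof}

\section{Control of the remainder via hypocoercivity}\label{S:rem}

From now on constants may depend on $r_\pm$. The dissipation that we will be able to control is
\[
\cD=\|\rho_{xx}\|^2+\|\rho_{xxx}\|^2+\|h\|_\nu^2+\|h_x\|_\nu^2+\|g_2\|_\nu^2+\|g_3\|_\nu^2 .
\]
It contains neither $\|\rho_x\|$ nor $\|g\|$, whose squares are not integrable in time for a diffusion wave. This section is devoted to the following a priori estimate, from which Theorem \ref{thm:1}(i) is deduced in \S\ref{S:global}.

\begin{Proposition}\label{prop:apriori}
There is $\eta>0$ with the following property. Let $F$ be a solution on $[0,T]$ with $r_-\le\rho_0\le r_+$, $r_-/2\le\rho\le2r_+$ and $N\le\eta$. Then there is a function $E(t)$, comparable to $\|\rho_x\|_{H^2}^2+\sum_{j=0}^3\|g_j\|^2$, such that
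\begin{gather}
\ddt E+c\cD\le0,\qquad E\le C\big(\|\rho_x\|^2+\cD\big),\label{E:lyap}\\
N(t)\le Ce^{-ct}N(0)+C\sup_{s\le t}e^{-c(t-s)}E(s)^{1/2},\label{E:N}\\
r_--CN(0)\le\rho\le r_++CN(0).\label{E:range}
\end{gather}
The constants are independent of $T$.
\end{Proposition}

\subsection{A hypocoercive estimate with variable density}

The plain energy estimate controls only $f^\perp$ and a boundary term. We add cross terms to recover everything except the long waves of $\Pi f$. The test functions are of the type used in \cite{EGKM,BCMT,CDZ}, and the regularization by $(1-\Delta)^{-1}$ comes from \cite{DMS}.

\begin{Lemma}\label{lem:hypo}
There is a quadratic form $\cE[f]$, comparable to $\|f\|^2$, with the following property. Let $r(t,x)$ be measurable with values in $[r_-/2,2r_+]$. Let $f$ and $S/\nu$ be bounded in $X$, with
\[
\partial_tf+v\cdot\nabla_zf+rLf=S
\]
and \eqref{E:bc}. Suppose that either $\Pi S=0$ or $\Pi f=0$. Then
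\[
\ddt\cE[f]+c\Big(\|f-(\Pi f)\sM\|_\nu^2+\|\partial_x(1-\partial_x^2)^{-1/2}\Pi f\|^2\Big)\le C\|\nu^{-1/2}S\|^2 .
\]
\end{Lemma}

\begin{proof}
Write $Pf=\big(a+u\cdot v+\theta(|v|^2-3)/2\big)\sM$, and set
\[
|f|_\partial^2=\int_{\R\times\partial\Omega}\int_{v\cdot n>0}(f-\sigma[f]\sM)^2\,v\cdot n,\qquad
\Lambda=\|f^\perp\|_\nu+|f|_\partial+\|\nu^{-1/2}S\| .
\]
By \eqref{E:bc}, the boundary term in the energy identity equals $|f|_\partial^2$. Either assumption on $\Pi$ gives $\langle S,f\rangle=\langle S,f-(\Pi f)\sM\rangle$. Hence
\begin{equation}\label{E:energy}
\ddt\|f\|^2+c\big(\|f^\perp\|_\nu^2+|f|_\partial^2\big)\le2\|\nu^{-1/2}S\|\,\|f-(\Pi f)\sM\|_\nu .
\end{equation}

{\bf Step 1: Auxiliary elliptic problems.} In $\R\times\Omega$ solve
\[
-\Delta\chi_\theta=\theta,\qquad-\Delta\chi_u-\tfrac13\nabla\dv\chi_u=u,\qquad(1-\Delta)\chi_a=a,
\]
with Dirichlet conditions for $\chi_\theta$ and $\chi_u$ and the Neumann condition for $\chi_a$. Put
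\[
\fa^2=-\langle a,\Delta\chi_a\rangle=\|\nabla\chi_a\|^2+\|\Delta\chi_a\|^2 .
\]
The Poincar\'e inequality in $\Omega$, and elliptic estimates summed over unit segments of the pipe, give
\[
\|\chi_\theta\|_{H^2}\le C\|\theta\|,\qquad\|\chi_u\|_{H^2}\le C\|u\|,\qquad\|\nabla\chi_a\|_{H^1}\le C\fa .
\]
For the last bound, subtract from $\chi_a$ its mean on each segment. Expand $a$ in the Neumann eigenfunctions of $\Omega$, with eigenvalues $0=\mu_0<\mu_1\le\dots$, and take the unitary Fourier transform in $x$. Then
\[
\fa^2=\sum_{l\ge0}\int\frac{\xi^2+\mu_l}{1+\xi^2+\mu_l}|\hat a_l(\xi)|^2\rmd\xi\ge c\|a-\Pi f\|^2+\|\partial_x(1-\partial_x^2)^{-1/2}\Pi f\|^2 .
\]
Thus the dissipation in the Lemma is at most $C(\|f^\perp\|_\nu^2+\|u\|^2+\|\theta\|^2+\fa^2)$.

Let $O(\Lambda)$ denote any function with $L^2$ norm at most $C\Lambda$. The moments of the equation are
\[
\partial_ta+\dv u=O(\Lambda),\quad
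\partial_tu+\nabla(a+\theta)+\dv O(\Lambda)=O(\Lambda),\quad
\partial_t\theta+\tfrac23\dv u+\dv O(\Lambda)=O(\Lambda),
\]
and $u\cdot n=0$ on the wall. Since $a=\chi_a-\Delta\chi_a$, we have $\|\nabla a\|_{H^{-1}}\le C\fa$, where $H^{-1}$ is the dual of $H^1_0$. Therefore
\begin{equation}\label{E:dtchi}
\|\nabla\partial_t\chi_\theta\|+\|\nabla\partial_t\chi_a\|\le C(\|u\|+\Lambda),\qquad
\|\nabla\partial_t\chi_u\|\le C(\fa+\|\theta\|+\Lambda).
\end{equation}

{\bf Step 2: The cross terms.} Define
\[
\psi_\theta=\tfrac12(|v|^2-5)\,v\cdot\nabla\chi_\theta\sM,\quad
\psi_u=\sum_{i,j}\big(v_iv_j-\tfrac13\delta_{ij}|v|^2\big)\partial_i\chi_u^j\sM,\quad
\psi_a=v\cdot\nabla\chi_a\sM .
\]
For each of these,
\[
\ddt\langle f,\psi\rangle=\langle f,v\cdot\nabla_z\psi\rangle-\int_{\R\times\partial\Omega}\int f\psi\,v\cdot n+\langle S-rLf,\psi\rangle+\langle f,\partial_t\psi\rangle .
\]
On the wall, $\int\psi\sM\,v\cdot n\rmd v=0$. This holds for $\psi_\theta$ because $\int|v|^2(|v|^2-5)M\rmd v=0$, for $\psi_u$ by parity, and for $\psi_a$ by the Neumann condition. We may therefore replace $f$ by $f-\sigma[f]\sM$ in the boundary term. The second and third terms, and the contribution of $f^\perp$ to the first, are then bounded by $C\Lambda\|\nabla\chi\|_{H^1}$. Computing Gaussian moments gives
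\[
\langle Pf,v\cdot\nabla_z\psi_\theta\rangle=-\tfrac52\|\theta\|^2,\qquad
\langle Pf,v\cdot\nabla_z\psi_u\rangle=-\|u\|^2,\qquad
\langle Pf,v\cdot\nabla_z\psi_a\rangle=-\fa^2+\langle\theta,\Delta\chi_a\rangle .
\]
The functions $\partial_t\psi_\theta$ and $\partial_t\psi_u$ are orthogonal to the kernel of $L$, while $\langle f,\partial_t\psi_a\rangle=\langle u,\nabla\partial_t\chi_a\rangle$. Using \eqref{E:dtchi} we obtain
\begin{align*}
\ddt\langle f,\psi_\theta\rangle&\le-2\|\theta\|^2+C\Lambda^2+C\Lambda\|u\|,\\
\ddt\langle f,\psi_u\rangle&\le-\tfrac12\|u\|^2+C\Lambda^2+C\Lambda(\fa+\|\theta\|),\\
\ddt\langle f,\psi_a\rangle&\le-\tfrac12\fa^2+C\big(\Lambda^2+\|u\|^2+\|\theta\|^2\big).
\end{align*}

{\bf Step 3: The functional.} For small $\epsilon_1>0$, the form $\mathcal I=\langle f,\psi_\theta+\psi_u+\epsilon_1\psi_a\rangle$ satisfies $|\mathcal I|\le C\|f\|^2$ and
\[
\ddt\mathcal I\le-c(\|\theta\|^2+\|u\|^2+\fa^2)+C\Lambda^2 .
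\]
Set $\cE=\|f\|^2+\epsilon_2\mathcal I$ with $\epsilon_2$ small. The Lemma follows from \eqref{E:energy}, Step 1, and Young's inequality.
\end{proof}

\subsection{Proof of Proposition \ref{prop:apriori}}

We take $\eta\le1$ and begin with some elementary bounds. If $q$ is bounded and $q_x\in H^1$, then $\int q_x^4=-3\int qq_x^2q_{xx}$, so
\begin{equation}\label{E:GN}
\|q_x^2\|\le3\|q\|_{L^\infty}\|q_{xx}\| .
\end{equation}
In particular $\|\rho_x^2\|\le C\|\rho_{xx}\|$. By Proposition \ref{prop:cell}, $\varphi_\rho$ and its $r$-derivatives $\varphi'_\rho,\varphi''_\rho$ are bounded in $Y$. From \eqref{E:defh} and \eqref{E:rho},
\begin{equation}\label{E:basic}
\|g_1\|_\nu\le\|h_x\|_\nu+C\|\rho_{xx}\|,\qquad\|\partial_x^j\rho_t\|\le\|g_{j+1}\|\quad(j=0,1,2).
\end{equation}
By the Sobolev inequality in $x$, the functions $\rho_x$, $\rho_{xx}$, $wg$ and $wg_1$ are bounded pointwise by $CN$.

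{\bf Step 1: The highest derivatives.} For $j=2,3$, each term of $S_j$ is a product of two factors. One of them is $\rho_x$, $\rho_{xx}$, $g$ or $g_1$, which we bound pointwise. The other is $\rho_{xx}$, $\rho_{xxx}$, $g_1$, $g_2$ or $g_3$, whose norm is at most $C\cD^{1/2}$. By \eqref{E:gap} and \eqref{E:Gamma}, $\|\nu^{-1/2}S_j\|\le CN\cD^{1/2}$. Apply Lemma \ref{lem:hypo} to $f_2$ and $f_3$. The two terms involving $\Pi f_j$ add up to $\|\rho_{xxx}\|^2$, so
\begin{equation}\label{E:1}
\ddt\big(\cE[f_2]+\cE[f_3]\big)+c\big(\|g_2\|_\nu^2+\|g_3\|_\nu^2+\|\rho_{xxx}\|^2\big)\le CN^2\cD .
\end{equation}

{\bf Step 2: The derivative of the remainder.} The function $h_x$ satisfies $\Pi h_x=0$ and solves \eqref{E:h} with source $\partial_xS_h-\rho_xLh$. Explicitly, this source is
\begin{align*}
&\rho_{xxt}\varphi_\rho+\rho_{xxx}v_1\varphi_\rho-\rho_{xt}\sM\\
&\quad+(\rho_{xx}\rho_t+2\rho_x\rho_{xt}+3v_1\rho_x\rho_{xx})\varphi'_\rho+\rho_x^2(\rho_t+v_1\rho_x)\varphi''_\rho+\Gamma(g_1,g)+\Gamma(g,g_1)-\rho_xLh .
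\end{align*}
After multiplication by $\nu^{-1/2}$, the first line has norm at most $C(\|g_3\|+\|\rho_{xxx}\|+\|g_2\|)$. The second has norm at most $CN\cD^{1/2}$, by \eqref{E:GN} and \eqref{E:basic}. Lemma \ref{lem:hypo} gives
\begin{equation}\label{E:2}
\ddt\cE[h_x]+c\|h_x\|_\nu^2\le C\big(\|g_2\|_\nu^2+\|g_3\|_\nu^2+\|\rho_{xxx}\|^2\big)+CN^2\cD .
\end{equation}

{\bf Step 3: The density.} Let $q=U(\rho)$. By \eqref{E:rho2}, $q_t=D(\rho)(q_{xx}-Z_x)$, and so
\[
\frac12\ddt\|q_x\|^2=-\int D(\rho)q_{xx}^2+\int D(\rho)q_{xx}Z_x .
\]
No quartic term appears, and $D$ is bounded below by Theorem \ref{thm:2}. Since $\rho_{xx}=q_{xx}/D-D'q_x^2/D^3$, inequality \eqref{E:GN} gives $\|\rho_{xx}\|\le C\|q_{xx}\|$. Hence
\begin{equation}\label{E:3}
\ddt\|q_x\|^2+c\|\rho_{xx}\|^2\le C\|h_x\|_\nu^2 .
\end{equation}

{\bf Step 4: The remainder.} We write
\[
\Gamma(g,g)=\Gamma(h,g)-\rho_x\Gamma(\varphi_\rho,h)+\rho_x^2\Gamma(\varphi_\rho,\varphi_\rho).
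\]
Together with \eqref{E:GN} and \eqref{E:basic}, this shows that $\|\nu^{-1/2}S_h\|\le C(\|\rho_{xx}\|+\|h_x\|_\nu+\|g_2\|+N\|h\|_\nu)$. Lemma \ref{lem:hypo} gives
\begin{equation}\label{E:4}
\ddt\cE[h]+c\|h\|_\nu^2\le C\big(\|\rho_{xx}\|^2+\|h_x\|_\nu^2+\|g_2\|_\nu^2\big)+CN^2\cD .
\end{equation}

{\bf Step 5: Proof of \eqref{E:lyap}.} Apart from $CN^2\cD$, each right side in \eqref{E:1}--\eqref{E:4} contains only quantities that are dissipated in the preceding inequalities. Choose in turn $1\ll A_1\ll A_2\ll A_3$ and set
\[
E=\cE[h]+A_1\|q_x\|^2+A_2\cE[h_x]+A_3\big(\cE[f_2]+\cE[f_3]\big).
\]
Then $\ddt E+c\cD\le CN^2\cD$, and the right side is absorbed if $\eta$ is small. The upper bound for $E$ in \eqref{E:lyap} is immediate. The stated equivalence follows from \eqref{E:defh}, \eqref{E:basic}, and the identity $\|f_j\|^2=\|\partial_x^j\rho\|^2+\|g_j\|^2$. In particular,
\begin{equation}\label{E:Zint}
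\int_t^T\|Z\|^2\rmd s\le C\int_t^T\cD\rmd s\le CE(t)\le CN(0)^2 .
\end{equation}

{\bf Step 6: Proof of \eqref{E:N}.} The quantity $N$ is comparable to $\|g\|_X+\sum_{j=1}^3\|f_j\|_X$. Write $L=\nu-K$ in \eqref{E:g} and \eqref{E:fj}, and apply Lemma \ref{lem:sup}(ii) to the $L^2_x$ norms of $g,f_1,f_2,f_3$, with $r_0=r_-/2$ and $r_1=2r_+$. By \eqref{E:grad}, \eqref{E:Gamma} and the pointwise bounds above, the right side of each equation, divided by $\nu$, has norm at most $C(E^{1/2}+N^2)$ in $X$. The $L^2$ norms of the four unknowns are at most $CE^{1/2}$. Thus
\[
\sup_{s\le t}e^{cs}N(s)\le CN(0)+C\sup_{s\le t}e^{cs}\big(E(s)^{1/2}+\eta N(s)\big),
\]
which gives \eqref{E:N} for small $\eta$.

{\bf Step 7: Proof of \eqref{E:range}.} The function $p=(\rho-r_+)_+$ vanishes initially and lies in $L^2$, since $p\le|\rho-\rho_0|$. By \eqref{E:rho2},
\[
\frac12\ddt\|p\|^2=-\int D(\rho)p_x^2+\int p_xZ\le C\|Z\|^2 .
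\]
So $\|p\|\le CN(0)$ by \eqref{E:Zint}, and $\|p\|_{L^\infty}^2\le\|p\|\,\|\rho_x\|\le CN(0)^2$. The same argument applies to $(r_--\rho)_+$. This proves Proposition \ref{prop:apriori}. \qed

\subsection{Proof of Theorem \ref{thm:main1}(i)}\label{S:global}

We first solve on a short interval. Suppose that at time $t_0$ we have $F\ge0$, $r_-/2\le\rho\le2r_+$, and $N(t_0)$ small. Let $\rho_*$ be the convolution of $\rho(t_0)$ with a fixed nonnegative mollifier. It has the same bounds as $\rho(t_0)$, and
\[
\|\rho_*'\|_{H^3}+\|\rho_*-\rho(t_0)\|_{H^3}\le CN(t_0).
\]
Writing $F=\rho_*M+\sM\tilde f$, we must solve
\[
(\partial_t+v\cdot\nabla_z+\rho_*\nu)\tilde f=\rho_*K\tilde f+\Gamma(\tilde f,\tilde f)-\rho_*'v_1\sM
\]
with \eqref{E:bc}. Regard the right side as given, and apply Lemma \ref{lem:sup}(i) successively to the $x$-derivatives of order at most three, which can be justified by difference quotients. In the norm of $L^\infty(t_0,t_0+t_*;X^3)$, with $t_*\le1$, the resulting map $\Phi$ satisfies
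\[
\|\Phi\tilde f\|\le C\big(N(t_0)+t_*\|\tilde f\|+\|\tilde f\|^2\big),\qquad
\|\Phi\tilde f-\Phi\tilde f'\|\le C\big(t_*+\|\tilde f\|+\|\tilde f'\|\big)\|\tilde f-\tilde f'\| .
\]
For a fixed small $t_*$ it is a contraction of a fixed small ball. We obtain a solution on $[t_0,t_0+t_*]$ with
\begin{equation}\label{E:local}
N(t)+\|\rho(t)-\rho(t_0)\|_{L^\infty}\le C_1N(t_0).
\end{equation}
By \eqref{E:rho}, any solution obeying the bounds in Theorem \ref{thm:1}(i) lies in this ball when $\delta_0$ is small. This gives uniqueness.

To see that $F\ge0$, let $F_-$ be its negative part and $Q^+$ the gain term. The loss term is $F$ times a frequency that is at least $r_-\nu/4$. Moreover,
\[
Q^+(F,F)\ge-Q^+(F_-,|F|)-Q^+(|F|,F_-),\qquad|F|\le2r_+M+CN(t_0)\sM/w .
\]
Hence $G=\|F_-/\sM\|_{L^2_x}$ satisfies \eqref{E:mild}, with zero data at $t_0$ and $H=C\tilde KG+CN(t_0)\nu w^{-1}\|G\|_Y$. Lemma \ref{lem:sup}(i) gives $\sup\|G\|_Y\le C(t_*+N(t_0))\sup\|G\|_Y$. Thus $G=0$, after decreasing $t_*$ if necessary.

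Finally, as long as the hypotheses of Proposition \ref{prop:apriori} hold, it gives $N\le C_2\delta$ and $r_--C_2\delta\le\rho\le r_++C_2\delta$. Choose $\delta_0$ so that $(1+C_1)C_2\delta_0\le\min(\eta,r_-/2)$ and so that the local construction applies whenever $N(t_0)\le C_2\delta_0$. By \eqref{E:local}, the hypotheses then persist for a further time $t_*$. Induction gives a global solution with the stated bounds. \qed

\section{Comparison with the diffusion equation}\label{S:compare}

It remains to prove parts (ii) and (iii) of Theorem \ref{thm:1}. Since $D$ is smooth and positive on $[r_-,r_+]$, equation \eqref{E:diff} is uniformly parabolic, and we may use the following classical facts \cite{LSU,Va}. For measurable data with values in $[r_-,r_+]$ there is a unique solution with values in that interval. It is smooth for $t>0$, with $|\bar\rho_x|\le Ct^{-1/2}$. The $L^1$ distance between two solutions does not increase. If $\rho_0'\in H^2$, then $\bar\rho_x$ is locally bounded in time with values in $H^2$, and $\|U(\bar\rho)_x\|$ is nonincreasing by the computation leading to \eqref{E:3}.

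\subsection{Proof of Theorem \ref{thm:1}(ii)}

Let $d=\rho-\bar\rho$ and $A(t)=\int_0^t\|Z\|\rmd s$. By \eqref{E:rho2}, $d=W_x$, where $W(0)=0$ and $W_t=(U(\rho)-U(\bar\rho))_x-Z$. Therefore
\[
\frac12\ddt\|W\|^2+c\|d\|^2\le\|Z\|\,\|W\|,
\]
which gives $\|W\|\le A$ and $\int_0^t\|d\|^2\rmd s\le CA(t)^2$. Next,
\[
\frac12\ddt\|d\|^2=-\int d_x\Big(D(\rho)d_x+\big(D(\rho)-D(\bar\rho)\big)\bar\rho_x-Z\Big)\le-c\|d_x\|^2+\frac Ct\|d\|^2+C\|Z\|^2 .
\]
Multiplying by $t^2$ and integrating, we find
\begin{equation}\label{E:comp}
t^2\|d(t)\|^2+\int_0^ts^2\|d_x\|^2\rmd s\le C\Big(tA(t)^2+\int_0^ts^2\|Z\|^2\rmd s\Big).
\end{equation}
By Cauchy--Schwarz and \eqref{E:Zint}, the right side is at most $Ct^2\delta^2$. Thus $\|d\|\le C\delta$. Also $\|d_x\|\le\|\rho_x\|+\|\bar\rho_x\|\le C\delta$, so $\|d\|_{L^\infty}\le C\delta$. Since $F-\bar\rho M=dM+\sM g$ and $\|g\|_{X^3}\le C\delta$, part (ii) follows. \qed

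\subsection{Proof of Theorem \ref{thm:1}(iii)}

Constants may now depend on the data, and $t\ge1$.

{\bf Step 1: Transferring decay from $\bar\rho$ to $F$.} Suppose that $E(t)\le Ct^{-\alpha}$. Summing \eqref{E:Zint} over dyadic intervals shows that the right side of \eqref{E:comp} is at most $Ct^{2-\alpha}$ if $0\le\alpha<1$, and at most $Ct$ if $1<\alpha<2$. In particular,
\begin{equation}\label{E:ddecay}
\|d(t)\|^2\le Ct^{-\min(\alpha,1)}\qquad\text{for }\alpha\in[0,2),\ \alpha\ne1 .
\end{equation}
If $0\le\alpha<1$, then \eqref{E:lyap}, \eqref{E:Zint} and \eqref{E:comp} also give
\begin{equation}\label{E:boot}
E(t)\le\frac2t\int_{t/2}^tE\rmd s\le\frac Ct\int_{t/2}^t\big(\|\bar\rho_x\|^2+\|d_x\|^2+\cD\big)\rmd s\le C\|\bar\rho_x(t/2)\|^2+Ct^{-1-\alpha}.
\end{equation}

{\bf Step 2: The self-similar wave.} Comparing $\bar\rho$ with its translates gives $\|\bar\rho_x\|_{L^1}\le\|\rho_0'\|_{L^1}$. Hence $\|\bar\rho_x\|^2\le Ct^{-1/2}$, and \eqref{E:boot} with $\alpha=0$ gives $E\le Ct^{-1/2}$. By \eqref{E:N} and \eqref{E:ddecay},
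\[
N(t)+\|d\|+\|d_x\|\le Ct^{-1/4}.
\]
Therefore $w|F-\bar\rho M|/\sM\le Ct^{-1/4}$.

The solution with step data is self-similar by uniqueness. The difference $\bar\rho-\Theta(x/\sqrt t)$ is initially integrable, so it stays bounded in $L^1$. Its Lipschitz constant is at most $Ct^{-1/2}$, so its supremum is at most $Ct^{-1/4}$. This proves the first estimate.

{\bf Step 3: The Gaussian.} Let $\rho_0(\pm\infty)=\rho_\infty$ and $b=\bar\rho-\rho_\infty$. Then $(1+|x|)b(0)\in L^1$, and $b$ solves the divergence form equation $b_t=(D(\bar\rho)b_x)_x$. Nash's estimate \cite{Na} gives $\|b\|_{L^\infty}\le Ct^{-1/2}$, and so $\|b\|^2\le Ct^{-1/2}$. The energy identity for $b$ on $[t/2,t]$ and the monotonicity of $\|U(\bar\rho)_x\|$ then give $\|b_x\|^2\le Ct^{-3/2}$.

Now \eqref{E:boot} with $\alpha=0$ gives $E\le Ct^{-1}$. Using it again with $\alpha=3/4$ gives $E\le Ct^{-3/2}$. Thus $\|g\|\le Ct^{-3/4}$, and $\|d\|\le Ct^{-1/2}$ by \eqref{E:ddecay}. Finally,
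\[
b_t-D_\infty b_{xx}=\partial_x\big[(D(\bar\rho)-D_\infty)b_x\big],\qquad\|(D(\bar\rho)-D_\infty)b_x\|(s)\le C(1+s)^{-5/4}.
\]
By Duhamel's formula,
\[
\|b(t)-e^{tD_\infty\partial_x^2}b(0)\|\le C\int_0^t(t-s)^{-1/2}(1+s)^{-5/4}\rmd s\le Ct^{-1/2}.
\]
Because $b(0)$ has a finite first moment, $e^{tD_\infty\partial_x^2}b(0)$ differs from $m$ times the heat kernel by $O(t^{-3/4})$ in $L^2$. This proves the second estimate and completes the proof of Theorem \ref{thm:1}.\label{end}\qed

\makeatletter\@ifundefined{r@thm:main1}{\global\@namedef{r@thm:main1}{{1}{}}}{}\makeatother

\begin{thebibliography}{99}\small

\bibitem{AD} K. Aoki and P. Degond, Homogenization of a flow in a periodic channel of small section, \emph{Multiscale Model. Simul.} 1 (2003), 304--334.

\bibitem{ADTY} K. Aoki, P. Degond, S. Takata and H. Yoshida, Diffusion models for Knudsen compressors, \emph{Phys. Fluids} 19 (2007), 117103.

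\bibitem{Bab} H. Babovsky, On Knudsen flows within thin tubes, \emph{J. Stat. Phys.} 44 (1986), 865--878.

\bibitem{BBP} H. Babovsky, C. Bardos and T. Platkowski, Diffusion approximation for a Knudsen gas in a thin domain with accommodation on the boundary, \emph{Asymptotic Anal.} 3 (1991), 265--289.

\bibitem{BCW} M. Beck, O. Chaudhary and C. E. Wayne, Rigorous justification of Taylor dispersion via center manifolds and hypocoercivity, \emph{Arch. Ration. Mech. Anal.} 235 (2020), 1105--1149.

\bibitem{BCD} J. Bedrossian, M. Coti Zelati and M. Dolce, Taylor dispersion and phase mixing in the non-cutoff Boltzmann equation on the whole space, \emph{Proc. Lond. Math. Soc.} 129 (2024).

\bibitem{BCMT} A. Bernou, K. Carrapatoso, S. Mischler and I. Tristani, Hypocoercivity for kinetic linear equations in bounded domains with general Maxwell boundary condition, \emph{Ann. Inst. H. Poincar\'e C} 40 (2023), 287--338.

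\bibitem{BGT} C. B\"orgers, C. Greengard and E. Thomann, The diffusion limit of free molecular flow in thin plane channels, \emph{SIAM J. Appl. Math.} 52 (1992), 1057--1075.

\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{CS} C. Cercignani and F. Sernagiotto, Cylindrical Poiseuille flow of a rarefied gas, \emph{Phys. Fluids} 9 (1966), 40--44.

\bibitem{CCLS} C.-C. Chen, I-K. Chen, T.-P. Liu and Y. Sone, Thermal transpiration for the linearized Boltzmann equation, \emph{Comm. Pure Appl. Math.} 60 (2007), 147--163.

\bibitem{CDL} H. Chen, R. Duan and S. Liu, The Boltzmann equation in an infinite layer: spectrum and asymptotics toward the heat equation, preprint, 2025.

\bibitem{CDZ} H. Chen, R. Duan and J. Zhang, Global dynamics of isothermal rarefied gas flows in an infinite layer, preprint, 2024.

\bibitem{DMS} J. Dolbeault, C. Mouhot and C. Schmeiser, Hypocoercivity for linear kinetic equations conserving mass, \emph{Trans. Amer. Math. Soc.} 367 (2015), 3807--3828.

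\bibitem{DW} R. Duan and Y. Wang, The Boltzmann equation with large-amplitude initial data in bounded domains, \emph{Adv. Math.} 343 (2019), 36--109.

\bibitem{EGKM} R. Esposito, Y. Guo, C. Kim and R. Marra, Non-isothermal boundary in the Boltzmann theory and Fourier law, \emph{Comm. Math. Phys.} 323 (2013), 177--239.

\bibitem{FT} H. Funagane and S. Takata, Hagen--Poiseuille and thermal transpiration flows of a highly rarefied gas through a circular pipe, \emph{Fluid Dyn. Res.} 44 (2012), 055506.

\bibitem{Guo} Y. Guo, Decay and continuity of the Boltzmann equation in bounded domains, \emph{Arch. Ration. Mech. Anal.} 197 (2010), 713--809.

\bibitem{HL} L. Hsiao and T.-P. Liu, Convergence to nonlinear diffusion waves for solutions of a system of hyperbolic conservation laws with damping, \emph{Comm. Math. Phys.} 143 (1992), 599--605.

\bibitem{Kn} M. Knudsen, Die Gesetze der Molekularstr\"omung und der inneren Reibungsstr\"omung der Gase durch R\"ohren, \emph{Ann. Phys.} 333 (1909), 75--130.

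\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'ceva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

\bibitem{Na} J. Nash, Continuity of solutions of parabolic and elliptic equations, \emph{Amer. J. Math.} 80 (1958), 931--954.

\bibitem{PP} W. G. Pollard and R. D. Present, On gaseous self-diffusion in long capillary tubes, \emph{Phys. Rev.} 73 (1948), 762--774.

\bibitem{SS} F. Sharipov and V. Seleznev, Data on internal rarefied gas flows, \emph{J. Phys. Chem. Ref. Data} 27 (1998), 657--706.

\bibitem{Sone} Y. Sone, \emph{Molecular Gas Dynamics: Theory, Techniques, and Applications}, Birkh\"auser, 2007.

\bibitem{Ta} G. I. Taylor, Dispersion of soluble matter in solvent flowing slowly through a tube, \emph{Proc. Roy. Soc. London A} 219 (1953), 186--203.

\bibitem{Va} J. L. V\'azquez, \emph{The Porous Medium Equation: Mathematical Theory}, Oxford Univ. Press, 2007.

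\bibitem{Vi} C. Villani, Hypocoercivity, \emph{Mem. Amer. Math. Soc.} 202 (2009), no.~950.

\bibitem{Zh} H. Zhao, Convergence to strong nonlinear diffusion waves for solutions of $p$-system with damping, \emph{J. Differential Equations} 174 (2001), 200--236.

\end{thebibliography}

\end{document}
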